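\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black,linktocpage=true]{hyperref}
\usepackage[top=1.3in,bottom=1.2in,left=1.3in,right=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Rt}{\widetilde{\bR}}
\newcommand{\HFhat}{\widehat{\mathit{HF}}}
\newcommand{\HFRhat}{\widehat{\mathit{HFR}}}
\newcommand{\SWF}{\mathit{SWF}}
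\newcommand{\SWFR}{\mathit{SWF}_{\!R}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\title{Real Floer homology and taut foliations without coorientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a three-manifold with involution whose real Seiberg--Witten Floer homology has minimal rank carries no taut foliation, with $C^1$ tangent planes, whose coorientation is reversed by the involution. We also show that the nonvanishing forced by such a foliation survives a large class of equivariant surgeries. Together with localization, this gives a Heegaard Floer obstruction to taut foliations that are not coorientable. In particular, on any Dehn surgery on an alternating knot, every taut foliation with $C^1$ tangent planes is coorientable.
\end{abstract}

\maketitle

\tableofcontents

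\section{Introduction}

A \emph{real three-manifold} is a closed, connected, oriented three-manifold $Y$ with a nontrivial orientation-preserving involution $\tau$. Floer theories for such pairs have been built from the Seiberg--Witten equations \cite{Li22,KMT,Miy} and, when $\tau$ has fixed points, from Heegaard diagrams \cite{GM}. Hendricks \cite{Hen} proved that real Heegaard Floer homology is a localization of the ordinary theory, which gives the upper bound
\begin{equation}\label{eqn:hendricks}
\dim \HFRhat(Y,\tau)\leq \dim \HFhat(Y).
\end{equation}
Lower bounds have come from the Euler characteristic \cite{Sri,Li26} and from cut-and-paste computations \cite{LO,BGX}. In this paper we give a lower bound with a geometric source, and combine it with localization to study foliations.

Our model is the theorem of Kronheimer--Mrowka--Ozsv\'ath--Szab\'o \cite{KMOS} and Ozsv\'ath--Szab\'o \cite{OS04} that an $L$-space has no coorientable taut foliation; see \cite{Bow,KR} for its extension to low regularity. Here an $L$-space is a rational homology sphere for which $\HFhat$, with coefficients in $\bF=\bZ/2\bZ$, has dimension one in each $\mathrm{spin}^c$ structure. Coorientability cannot be dropped from this theorem, as Example~\ref{ex:sharp} illustrates. A foliation $\cF$ of an oriented three-manifold $N$ has a class $w(\cF)\in H^1(N;\bF)$, the first Stiefel--Whitney class of its normal line, which vanishes exactly when $\cF$ is coorientable. If $w(\cF)\neq 0$, one can apply the theorem to the corresponding double cover. But that cover can be an $L$-space only if $N$ is one \cite{LM18b}, so this approach says nothing about most manifolds, and it makes no use of the deck transformation.

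In this paper a \emph{foliation} is an integrable plane field of class $C^1$. This includes foliations of class $C^2$, and the weak foliations of smooth Anosov flows \cite{Has}. A foliation is \emph{taut} if every point lies on a smooth closed transversal. A \emph{real foliation} of $(Y,\tau)$ is a cooriented foliation which $\tau$ preserves while reversing its coorientation. When $\tau$ is free, real foliations are the lifts of those foliations of $Y/\tau$ for which $w$ is the class of the cover. When $\tau$ is not free, its fixed circles lie in leaves.

Write $H^*_-$ for the $(-1)$-eigenspace of $\tau^*$ on real cohomology. If $H^1_-(Y)=0$, each real $\mathrm{spin}^c$ structure $\fs$ on $Y$ has a real Floer spectrum $\SWFR(Y,\fs)$. We call $(Y,\tau)$ a \emph{real $L$-space} if $H^1_-(Y)=0$ and
\[\dim \Ht_*(\SWFR(Y,\fs);\bF)=1\quad\text{for all }\fs.\]
By the Seiberg--Witten counterpart of \eqref{eqn:hendricks}, an $L$-space is a real $L$-space for each of its involutions (Proposition~\ref{prop:localization}).

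\begin{thm}\label{thm:main}
A real $L$-space has no taut real foliation.
\end{thm}

As in \cite{KM04,OS04}, the plan is to embed a foliated manifold in a closed symplectic four-manifold, and the difficulty is to make the involution extend. We first remove its fixed circles by Weinstein handles. We then attach further symplectic handles that split the boundary into two components exchanged by $\tau$. One of these can be capped by the ordinary theory, and the other by a conjugate copy of the same cap. The result is a real version of the capping theorem of Eliashberg and Etnyre (Theorem~\ref{thm:caps}). A localization argument converts Taubes's nonvanishing theorem for the closed manifold into a statement about its real Bauer--Furuta invariant, which therefore cannot factor through a real $L$-space.

The real statement has a feature with no counterpart in the ordinary one: its conclusion persists under surgery on \emph{arbitrary} knots along which the foliation fails to be coorientable. Suppose $w\in H^1(N;\bF)$ is nonzero and $J\subset N$ is a link with $w(J_i)=1$ for every component $J_i$. Let $N'$ be obtained by Dehn surgery on $J$, and let $\Delta_i$ be the distance from the $i$th surgery slope to the meridian of $J_i$. The double cover of $N-J$ defined by $w$ extends to a double cover of $N'$, branched along the cores of those surgery tori for which $\Delta_i$ is odd. We denote this real three-manifold by $\Sigma_w(N')$.

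\begin{thm}\label{thm:surgery}
Let $N$ be a closed, connected, oriented three-manifold with a taut foliation $\cF$ such that $w=w(\cF)\neq0$. Let $J$ and $N'$ be as above, and suppose that $\Delta_i\not\equiv 2 \pmod 4$ for all $i$. Then $\Sigma_w(N')$ is not a real $L$-space. In particular, it is not an $L$-space.
\end{thm}

No relation between $J$ and $\cF$ is assumed beyond the homological one, and the congruence condition is necessary (Example~\ref{ex:sharp}). Our main application is to knots in the three-sphere, for which the branched double cover $\Sigma(K)$ turns out to constrain all Dehn surgeries at once.

\begin{thm}\label{thm:knots}
Let $K\subset S^3$ be a knot such that $\Sigma(K)$ is a real $L$-space; for example, let $K$ be alternating or quasi-alternating. Then every taut foliation of every Dehn surgery on $K$ is coorientable. In particular, every Anosov flow on such a surgery has coorientable weak foliations.

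The same conclusion holds for any knot obtained from $K$ by a finite sequence of moves, each of which adds a multiple of four full twists along an unknot having odd linking number with the knot.
\end{thm}

If $K$ is alternating and not a torus knot, then no nontrivial surgery on $K$ is an $L$-space \cite{OS05b}. So the ordinary obstruction applies neither to the surgeries nor to their double covers. For $L$-space knots the two obstructions can be combined to exclude taut foliations altogether.

\begin{cor}\label{cor:lens}
Let $K$ be a nontrivial knot such that $S^3_n(K)$ is a lens space for some positive multiple $n$ of four. Then every taut foliation of every Dehn surgery on $K$ is coorientable. For rational $r\geq 2g(K)-1$, the manifold $S^3_r(K)$ has no taut foliation, coorientable or not.
\end{cor}

\begin{example}
Let $K_d$ be the closure of the three-braid $(\sigma_1\sigma_2)^{3d}\sigma_1\sigma_2^{-1}$, for $d>0$. It is obtained from the unknot by $d$ full twists on three strands, and it is hyperbolic for large $d$ because $\sigma_1\sigma_2^{-1}$ is pseudo-Anosov. It is also the closure of $(\sigma_1\sigma_2)^{3d-1}\sigma_1^2$, an $L$-space knot of genus $3d-1$ \cite{Vaf}. If four divides $d$, it follows from Theorem~\ref{thm:knots} that $S^3_r(K_d)$ has no taut foliation for any rational $r\geq 6d-3$.
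\end{example}

\begin{rem}
Two of the ingredients have close precedents. The real Seiberg--Witten equations on almost complex manifolds are due to Tian and Wang \cite{TW}. Nonvanishing was proved for real K\"ahler surfaces by Nakamura \cite{Nak} and for real symplectic manifolds by Baraglia \cite{Bar}; Proposition~\ref{prop:taubes} is a form of Baraglia's result, proved here in the formulation we need. The principle that real invariants are insensitive to cutting along pieces with no anti-invariant cohomology appears in Miyazawa's work \cite{Miy} and in the excision theorem of Miyazawa, Park, and Taniguchi \cite{MPT}, who relate a knot to its zero-surgery. Proposition~\ref{prop:persist} rests on the same principle.
\end{rem}

\begin{rem}
We do not treat foliations whose tangent planes are merely continuous. Regularity is used only in Lemma~\ref{lem:contact}, and an equivariant version of the approximation theorems of \cite{Bow,KR} would remove the hypothesis. Also, although Guth and Manolescu expect their groups to agree with the gauge-theoretic ones, we work with the latter throughout and make no claim about $\HFRhat$.
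\end{rem}

\subsection*{Organization} Section~\ref{sec:realsw} reviews real Floer spectra, their gluing theorem, and localization. Section~\ref{sec:review} collects the facts we use about foliations, open books, and ordinary symplectic caps. In Section~\ref{sec:caps} we construct real caps and embed a manifold with a taut real foliation in a closed real symplectic manifold. Theorems~\ref{thm:main} and~\ref{thm:surgery} are proved in Section~\ref{sec:proof}. In Section~\ref{sec:examples} we deduce Theorem~\ref{thm:knots} and Corollary~\ref{cor:lens}, and give examples showing that the hypotheses are needed.

\section{Review of real Seiberg--Witten Floer theory}\label{sec:realsw}

\subsection{Real manifolds}

Three- and four-manifolds are smooth, compact, and oriented. A \emph{real four-manifold} is a connected four-manifold, possibly with boundary, with an orientation-preserving involution $\tau$ whose fixed set is empty or a surface. A differential form is \emph{anti-invariant} if $\tau^*$ multiplies it by $-1$. We write $b^+_-(X)$ for the dimension of a maximal positive subspace of $H^2_-(X,\partial X)$. Mayer--Vietoris sequences of invariant decompositions remain exact for $H^*_-$. For a real three-manifold, Poincar\'e duality shows that $H^1_-(Y)=0$ implies $H^*_-(Y)=0$.

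A \emph{real $\mathrm{spin}^c$ structure} is a $\mathrm{spin}^c$ structure together with an antilinear isometric involution $I$ of the spinor bundle which covers $\tau$ and respects Clifford multiplication; see \cite{Li22,KMT}. A spin structure to which $\tau$ has a lift $\widetilde\tau$ of order four gives an example, with $I=j\widetilde\tau$ and $j$ the quaternionic structure. Two real $\mathrm{spin}^c$ structures differ by a line bundle with an antilinear involution. When $\tau$ is free, such bundles are classified by the second cohomology of the quotient with twisted integer coefficients.

\subsection{Floer spectra and gluing}

Let $G=\{\pm1\}$ be the group of constant gauge transformations commuting with $I$, and let $\Rt$ be its sign representation. Reduced homology and Borel cohomology have coefficients in $\bF$, and $H^*_G(\mathrm{pt})=\bF[v]$.

Let $(Y,\fs)$ be a real $\mathrm{spin}^c$ three-manifold with $H^1_-(Y)=0$. Finite-dimensional approximation of the $I$-invariant Seiberg--Witten flow defines the $G$-spectrum $\SWFR(Y,\fs)$. It is a formal desuspension of a finite $G$-complex, normalized so that its $G$-fixed part is $S^0$. Formal suspensions by rational multiples of $\Rt$ are allowed. The construction is due to Konno, Miyazawa, and Taniguchi \cite{KMT}; we use it in the generality of \cite[Section 2]{Miy}, where $\tau$ may be free and $b_1(Y)$ may be positive. We set $\SWFR(\emptyset)=S^0$, and for a $\mathrm{spin}^c$ four-manifold we put
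\[k(X,\fs)=\tfrac18\big(c_1(\fs)^2-\sigma(X)\big).\]

\begin{thm}[{\cite[Section 2.3]{Miy}}]\label{thm:gluing}
Let $(X,\fs)$ be a real $\mathrm{spin}^c$ four-manifold with $H^1_-(X)=0$, whose boundary $Y$ is empty or is connected with $H^1_-(Y)=0$. Put $k=k(X,\fs)$ and $b=b^+_-(X)$. There is a stable $G$-map
\[\Psi(X,\fs)\colon S^{k\Rt}\longrightarrow S^b\wedge \SWFR(Y,\fs|_Y),\]
whose $G$-fixed part is the inclusion $S^0\to S^b$. If a closed real $\mathrm{spin}^c$ four-manifold is the union $X_0\cup_YX_1$ of two such pieces, then
\[\Psi(X_0\cup_Y X_1)=\epsilon\circ\big(\Psi(X_0)\wedge\Psi(X_1)\big),\]
where $\epsilon\colon\SWFR(Y)\wedge\SWFR(-Y)\to S^0$ is the duality map.
\end{thm}

\begin{example}\label{ex:circle}
Give $S^1\times B^3$ the free involution $\tau(z,x)=(-z,x)$. It has a unique real $\mathrm{spin}^c$ structure, since the quotient is homotopy equivalent to a circle. Both it and its boundary have $H^*_-=0$. It has an invariant metric of positive scalar curvature which is a product near the boundary. Thus the flow on the boundary has a single, nondegenerate, reducible critical point, and the Dirac operator of $S^1\times B^3$ has index zero. It follows that $\SWFR(S^1\times S^2)\simeq S^0$ for this involution and real $\mathrm{spin}^c$ structure.
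\end{example}

\subsection{Localization}

For Floer spectra, the analog of \eqref{eqn:hendricks} comes from classical Smith theory; compare \cite{BH}.

\begin{prop}\label{prop:localization}
If $(Y,\tau)$ is a real three-manifold and $Y$ is an $L$-space, then $(Y,\tau)$ is a real $L$-space.
\end{prop}

\begin{proof}
Let $\fs$ be a real $\mathrm{spin}^c$ structure. The Conley index defining Manolescu's spectrum $\SWF(Y,\fs)$ can be chosen to be a finite complex on which $I$ acts, and its $I$-fixed set is a Conley index defining $\SWFR(Y,\fs)$; see \cite{KMT} or \cite[Section 2.4]{Jo}. By \cite{LM18a} and \cite{KLT}, the reduced homology of $\SWF(Y,\fs)$ is $\HFhat(Y,\fs)$, which has dimension one. By Smith's theorem, the reduced homology of the fixed set has dimension one as well.
\end{proof}

\section{Review of foliations, open books, and caps}\label{sec:review}

We need one fact about the dynamics of foliations.

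\begin{thm}[\cite{DK}]\label{thm:sacksteder}
If a cooriented foliation of a closed three-manifold has no nonzero transverse invariant measure, then each of its minimal sets contains a loop in a leaf whose holonomy has derivative different from one.
\end{thm}

For foliations of class $C^2$ this goes back to Sacksteder and Ghys; see \cite[Section 1.2]{ET}. For the weak foliations of an Anosov flow, periodic orbits provide the loops. The $C^1$ statement is due to Deroin and Kleptsyn.

Next we recall the real open books of \"Ozt\"urk and Salepci. They show that every real contact structure is supported by a real open book, that every real open book carries a real contact structure by an equivariant Thurston--Winkelnkemper construction, and that the supported structure is unique up to equivariant isotopy. Together these give the following.

\begin{thm}[\cite{OzSa}]\label{thm:openbook}
Let $(Y,\tau)$ be a real three-manifold with $\tau$ free, and let $\xi$ be a positive contact structure defined by an anti-invariant form. There are an open book $\theta\colon Y-L\to\bR/2\pi\bZ$ with $\theta\circ\tau=-\theta$, and an anti-invariant form $\lambda$ defining $\xi$ with its coorientation, such that $d\lambda$ is positive on the pages and
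\[\lambda=f(r)\,d\varphi+r^2\,d\theta,\qquad f>0,\]
in coordinates $(\varphi,r,\theta)$ on a neighborhood $S^1\times D^2$ of each component of $L$.
\end{thm}

Positivity on the pages means that $f'(r)<0$ for $r>0$. We will also use Eliashberg's way of making a weakly convex boundary strongly convex \cite{Eli}.

\begin{lem}\label{lem:collar}
Let $\lambda$ and $\omega=d\zeta$ be forms on a closed three-manifold $Y$ with $\lambda\wedge d\lambda>0$ and $\lambda\wedge\omega>0$. For large $T$ there is a symplectic form on $[0,3T]\times Y$ which restricts to $\omega$ on $\{0\}\times Y$ and equals $d(t\lambda)$ for $t\geq 2T$. It is anti-invariant if $\lambda$ and $\zeta$ are.
\end{lem}

\begin{proof}
Let $\chi\colon[0,3]\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,3]$. For $\Omega=d(\chi(t/T)\zeta+t\lambda)$ we have
\[\Omega\wedge\Omega=2\,dt\wedge(\lambda+T^{-1}\chi'\zeta)\wedge(\chi\omega+t\,d\lambda).\]
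This is positive for $t\leq T$, and for $t\geq T$ it equals $2t\,dt\wedge(\lambda\wedge d\lambda+O(T^{-1}))$.
\end{proof}

A \emph{symplectic fibration} is a closed three-manifold $Y$, fibered over the circle with connected fibers, together with a closed two-form $\omega$ which is an area form on each fiber.

\begin{lem}\label{lem:ordinarycap}
For every symplectic fibration $(Y,\omega)$ there is a simply connected symplectic four-manifold $C$ with $\partial C=-Y$ whose symplectic form restricts to $\omega$.
\end{lem}

\begin{proof}
Eliashberg \cite[Section 3]{Eli} shows that $(Y,\omega)$, with either orientation, bounds a symplectic four-manifold, which can be taken to be the product of the fiber with a disk if the holonomy is Hamiltonian. This settles the case in which the fiber is a sphere.

Otherwise, the tangent planes to the fibers can be $C^0$-approximated by a positive contact structure \cite[Theorem 2.4.1]{ET}, and Eliashberg's four-manifold is a weak filling of it. Weinstein two-handles can be attached to weak fillings \cite{EH}. Attaching them along knots of infinite order in homology, we make the boundary a rational homology sphere. Lemma~\ref{lem:collar} then makes it strongly convex. Finally, every weakly fillable contact three-manifold has a simply connected cap with strongly concave boundary \cite{EMM}. Let $C$ be the union of everything we have attached to $Y$. It is obtained from the last cap by adding two-handles, so it is simply connected.
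\end{proof}

\section{Construction of real symplectic caps}\label{sec:caps}

A \emph{real symplectic manifold} is a real four-manifold with an anti-invariant symplectic form. We use without further comment the equivariant forms of the standard neighborhood theorems, which follow by applying Moser's method to averaged data. In particular, real symplectic manifolds with boundary components $Y$ and $-Y$ can be glued whenever their involutions and symplectic forms have the same restrictions to $Y$.

\subsection{From foliations to contact structures}

The following is an equivariant version of the linear perturbation theorem of Eliashberg and Thurston \cite[Theorem 2.1.2]{ET}. The point is that the condition on the perturbation is linear, and so survives averaging. We include a version of their argument because of the low regularity.

\begin{lem}\label{lem:contact}
Let $(Y,\tau)$ be a real three-manifold with $H^1_-(Y)=0$ and a taut real foliation $\cF$. There are smooth anti-invariant one-forms $\alpha_\pm$ and a smooth, closed, anti-invariant two-form $\omega$ such that
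\[\alpha_\pm\wedge\omega>0,\qquad \alpha_+\wedge d\alpha_+>0,\qquad \alpha_-\wedge d\alpha_-<0.\]
\end{lem}

\begin{proof}
Let $\alpha$ be a $C^1$ form defining $\cF$ with its coorientation. Replacing it by $\alpha-\tau^*\alpha$, we may assume that it is anti-invariant. A thin tubular neighborhood of a closed transversal supports a closed two-form which is nonnegative on $\cF$ and positive along the transversal. A finite sum of these gives a closed form $\omega$ with $\alpha\wedge\omega>0$. Since $\tau$ preserves orientation, $-\tau^*\omega$ has the same property, so we may take $\omega$ to be anti-invariant. It is then exact, because $H^2_-(Y)=0$. A transverse invariant measure would define a closed current which is positive on $\omega$, so there is none, and Theorem~\ref{thm:sacksteder} applies.

Fix a volume form, and write $d\alpha=\eta\wedge\alpha$ with $\eta$ continuous. For a $C^1$ vector field $Z$ tangent to $\cF$, put
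\[D(Z)=\dv Z-2\eta(Z).\]
Then $D$ is additive, and $D(gZ)=Zg+gD(Z)$ for a $C^1$ function $g$. Let $\cU$ be the open set of points $x$ for which some such $Z$ has $D(Z)\geq0$ everywhere and $D(Z)(x)>0$. We will show that $\cU=Y$.

First, $\cU$ meets every minimal set. Let $c$ be the loop given by Theorem~\ref{thm:sacksteder}. The derivative of the holonomy is a homomorphism on the first homology of the leaf, so we may assume that $c$ is embedded and that this derivative is a number $\rho<1$. Choose $Z$ tangent to $\cF$ with $c$ as a periodic orbit. The linearized return map has eigenvalues $\rho$ and $\rho'>0$, where $\rho'$ belongs to the direction within the leaf. Let $Z'$ be tangent to $\cF$ and transverse to $c$, and let $u$ be a function with $u=0$ and $Z'u=1$ along $c$. By adding a multiple of $uZ'$ to $Z$ we can give $\rho'$ any positive value, and we arrange that $\rho<\rho'<1$. Then $c$ is an attracting orbit, and the integral of $D(Z)$ over one period is
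\[\log(\rho\rho')-2\log\rho>0.\]
Hence there is a function $\psi$ with $Z\psi+D(Z)>0$ along $c$. After replacing $Z$ by $e^\psi Z$, we have $D(Z)>0$ on a neighborhood of $c$. A suitable nonincreasing function of a Lyapunov function for $c$ is a function $g\geq 0$, supported in this neighborhood, with $g=1$ on $c$ and $Zg\geq0$. The field $gZ$ shows that $c\subset\cU$.

Second, $\cU$ is a union of leaves. Let $x\in\cU$, with corresponding field $Z_x$, and let $y\neq x$ be a point of the same leaf. Choose $Z$ tangent to $\cF$ with an embedded orbit segment from $y$ to $x$. Take a flow box $[-\varepsilon,1+\varepsilon]\times D^2$ for $Z$, with coordinates $(s,p)$, in which $y=(0,0)$, $x=(1,0)$, and $D(Z_x)>0$ on the part where $s\geq1-\varepsilon$. Fix $\kappa>\max|D(Z)|$. Let $g=g_1(s)g_2(p)$ be a product of nonnegative functions, supported in the interior of the box, with $g(y)>0$ and $g_1'\geq\kappa g_1$ for $s\leq1-\varepsilon$. Then $D(gZ)$ is positive at $y$, and can be negative only where $s\geq1-\varepsilon$. Adding a large multiple of $Z_x$ to $gZ$ shows that $y\in\cU$.

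Thus $Y-\cU$ is a closed union of leaves containing no minimal set, so it is empty. By compactness and additivity there is a field $Z$ with $D(Z)>0$ everywhere. Since $Z$ is tangent to $\cF$, we can write $\iota_Z\vol=\beta\wedge\alpha$ with $\beta$ of class $C^1$. Then
\[\beta\wedge d\alpha=-\eta(Z)\,\vol\qquad\text{and}\qquad \alpha\wedge d\beta-\beta\wedge d\alpha=(\dv Z)\,\vol,\]
so that
\begin{equation}\label{eqn:linear}
\alpha\wedge d\beta+\beta\wedge d\alpha=D(Z)\,\vol>0.
\end{equation}
The left side is also positive for $-\tau^*\beta$, so we may take $\beta$ to be anti-invariant. Since $\alpha\wedge d\alpha=0$, the forms $\alpha\pm s\beta$ satisfy the required inequalities for small $s>0$. So do any smooth anti-invariant forms $\alpha_\pm$ which are sufficiently $C^1$-close to them.
\end{proof}

\subsection{Caps}

\begin{thm}\label{thm:caps}
Let $(Y,\tau)$ be a real three-manifold with $H^1_-(Y)=0$. Let $\lambda$ be an anti-invariant one-form and $\omega$ a closed anti-invariant two-form, with $\lambda\wedge d\lambda>0$ and $\lambda\wedge\omega>0$. Then there is a simply connected real symplectic manifold $(P,\Omega)$ with
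\[\partial P=-Y,\qquad \Omega|_Y=\omega,\qquad b^+_-(P)\geq1,\]
whose involution extends $\tau$.
\end{thm}

\begin{proof}
We build $P$ outward from $Y$. Since $H^2_-(Y)=0$, the form $\omega$ has an anti-invariant primitive, and we begin with the collar $[0,3T]\times Y$ of Lemma~\ref{lem:collar}.

\emph{Step 1: removing the fixed set.} Each fixed circle of $\tau$ is Legendrian, because $\lambda$ is anti-invariant. It has a neighborhood which is equivariantly contactomorphic to a neighborhood of the zero section in $J^1S^1$, with the involution $(q,p,z)\mapsto(q,-p,-z)$. Weinstein's two-handle \cite{Wei} lies in $T^*\bR^2$ and has Liouville form $\sum(2p_i\,dq_i+q_i\,dp_i)$, which is anti-invariant under $(q,p)\mapsto(q,-p)$. The fixed set in the handle is its core. So we can attach such a handle equivariantly along each fixed circle. The new boundary $Y_1$ is strongly convex for an anti-invariant Liouville form, and $\tau$ acts freely on it.

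\emph{Step 2: passing to a fibration.} Apply Theorem~\ref{thm:openbook} to $Y_1$, obtaining an open book $(L,\theta)$ and a contact form $\lambda_1$. Scale $\lambda_1$ by a large constant, rescaling $r$ accordingly, and attach an invariant piece of the symplectization. We may then assume that the symplectic form is $d(e^s\lambda_1)$ on a collar $\{-\varepsilon<s\leq0\}$ of $Y_1$. The involution reverses the orientation of $L$ and has no fixed points, so it exchanges the components of $L$ in pairs.

Along one component of each pair we attach Eliashberg's handle \cite{Eli}, in the following model. On $\bC^2$ put
\[p=f(0)+1-\tfrac12|z_1|^2,\qquad q=\tfrac12|z_2|^2,\qquad \varphi=-\arg z_1,\qquad\theta=\arg z_2,\]
so that the standard symplectic form is $dp\wedge d\varphi+dq\wedge d\theta$. The formula $(p,q)=e^s(f(r),r^2)$ embeds the part $\{r\leq\delta\}$ of the collar symplectically in $\bC^2$. Since $f$ is decreasing, $Y_1$ goes to a graph $q=h_0(p)$ over $[f(\delta),f(0)]$, and the collar lies below it. Extend $h_0$ by zero to $[f(\delta),f(0)+1]$. Choose a smooth positive function $h\geq h_0$ on this interval which equals $h_0$ near the left endpoint and is constant near the right one. Attach the region
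\[\{h_0(p)\leq q\leq h(p)\}\subset\bC^2.\]
This adds a two-handle. The function $\theta$ is defined on all of the new boundary $\{q=h(p)\}$, and its level sets there are disks on which the symplectic form is the area form $dp\wedge d\varphi$.

Along the other component of each pair, attach a copy of this region by means of $\tau$, with the opposite symplectic form. The involution extends by exchanging the copies. The new boundary is a symplectic fibration $\theta\colon Y_2\to\bR/2\pi\bZ$ with $\theta\circ\tau=-\theta$, and $\tau$ is still free on it.

\emph{Step 3: splitting the boundary.} The fibers $F_0$ and $F_\pi$ have the same genus and area, and $\tau$ acts on each freely and reverses its orientation. Their quotients are nonorientable surfaces of the same Euler characteristic and area. By Moser's theorem there is an area-preserving diffeomorphism between the quotients, and one of its two lifts is an equivariant symplectomorphism $F_0\to F_\pi$. We use it to identify both fibers with a single surface $(F,\omega_F,\tau_F)$.

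Near either fiber, the characteristic flow of $Y_2$ and the neighborhood theorem identify the four-manifold with the product of $F$ and a half-disk $\{x\leq0\}$ in the plane, with
\[\Omega=\omega_F+dx\wedge dy,\qquad\tau(u,x,y)=(\tau_F(u),x,-y).\]
Move the second half-disk by the map $(x,y)\mapsto(1-x,-y)$, which preserves $dx\wedge dy$ and commutes with reflection in the $x$-axis. Join the two half-disks by a band $R\subset\{0\leq x\leq1\}$ around the $x$-axis which is symmetric under this reflection, and flared at its ends so that no corners are created. Attach $F\times R$, with the form and involution given by the same formulas.

The fibers $F_0$ and $F_\pi$ cut $Y_2$ into two halves, exchanged by $\tau$. Each edge of $R$ joins the two ends of one half. So the new boundary is a disjoint union $Y_3\sqcup\tau(Y_3)$ of two symplectic fibrations.

\emph{Step 4: capping.} Attach to $Y_3$ the cap $C$ of Lemma~\ref{lem:ordinarycap}, and attach to $\tau(Y_3)$ a copy of $C$ with the opposite symplectic form. The involution extends by exchanging the copies. This completes the construction of $(P,\Omega)$.

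The union of $F\times R$ with a collar of $Y_2$ is an $F$-bundle over a pair of pants, whose fundamental group is generated by those of $Y_3$ and $\tau(Y_3)$. Its union with the two caps is therefore simply connected. The manifold $P$ is obtained from this union by attaching the two-handles of Steps 1 and 2 upside down, so $P$ is simply connected.

Finally, let $P'$ be the complement of $[0,2T)\times Y$ in $P$. Near $\partial P'$ we have $\Omega=d(t\lambda)$. Cut off $t\lambda$ to obtain an anti-invariant one-form $\Lambda$ on $P'$ which agrees with it near the boundary. Then $\Omega-d\Lambda$ defines a class in $H^2_-(P',\partial P')$, and Stokes's theorem gives
\[\int_{P'}(\Omega-d\Lambda)^2=\int_{P'}\Omega^2+4T^2\int_Y\lambda\wedge d\lambda>0.\]
Hence $b^+_-(P)\geq1$.
\end{proof}

\begin{cor}\label{cor:embedding}
Let $(Y,\tau)$ be a real three-manifold with $H^1_-(Y)=0$ and a taut real foliation. Then there is a closed real symplectic manifold $X=X_0\cup_YX_1$ in which each $X_i$ is invariant and simply connected, and has $b^+_-(X_i)\geq1$.
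\end{cor}

\begin{proof}
Take the forms of Lemma~\ref{lem:contact}. For small $\varepsilon>0$, the anti-invariant form $\omega+\varepsilon\,d(t\alpha_+)$ on $[-1,1]\times Y$ is symplectic, and its restrictions to the two ends have positive wedge product with $\alpha_\pm$. Theorem~\ref{thm:caps} applies to the boundary component $Y$ with $\lambda=\alpha_+$, and to the boundary component $-Y$ with $\lambda=-\alpha_-$. Attach the two caps, and cut the result along $\{0\}\times Y$.
\end{proof}

\section{Proof of nonvanishing for real Floer homology}\label{sec:proof}

\subsection{A mod two invariant}

Let $f\colon S\to S'$ be a based $G$-map between representation spheres of the same dimension $n$, and suppose that $\dim (S')^G\geq\dim S^G+2$. Then the restriction of $f$ to fixed sets is null-homotopic, by a null-homotopy which is unique up to homotopy. So $f$ factors, uniquely up to homotopy, through a $G$-map $\bar f\colon S/S^G\to S'$. The quotient $(S-S^G)/G$ is a connected $n$-manifold, so $\Ht^n_G(S/S^G)=\bF$. We define
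\[m(f)=\bar f^*(\Theta)\in\bF,\]
where $\Theta\in\Ht^n_G(S')$ is the Thom class.

Equivalently, let $y\neq\infty$ be a fixed point of $S'$ not in $f(S^G)$. The null-homotopy can be chosen to avoid $y$. So $m(f)$ is the number modulo two of $G$-orbits in $f^{-1}(y)$, after a generic equivariant perturbation away from $S^G$. This description shows that $m(f)$ is unchanged by suspension.

\begin{lem}\label{lem:m}
Let $f\colon S\to S'$ be as above.
\begin{enumerate}
\item If a $G$-map $u\colon S\to S$ has odd degree on $S^G$, then $m(f\circ u)=m(f)$.
\item Suppose that $f$ is homotopic to a composite $S\xrightarrow{f_0}E\xrightarrow{f_1}S'$, where $E$ is a finite $G$-complex with $\dim\Ht_*(E)=1$. Suppose that $E^G$ is homotopy equivalent to a sphere of dimension strictly between those of $S^G$ and $(S')^G$. Then $m(f)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $E$ is any finite $G$-complex with $\dim\Ht_*(E)=1$, then $\Ht^*_G(E)$ is free of rank one over $\bF[v]$. The restriction $\Ht^*_G(E)\to\Ht^*_G(E^G)$ has $v$-torsion kernel by Borel localization, and so it is injective.

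For (1), the map $u^*$ is the identity on $\Ht^*_G(S^G)$, and hence on $\Ht^*_G(S)$. By the five lemma it is an isomorphism on $\Ht^n_G(S/S^G)=\bF$, which proves the claim.

For (2), both $f_0$ and $f_1$ are null-homotopic on fixed sets for dimension reasons. So $f_0$ factors through a map $\bar f_0\colon S/S^G\to E$, and $m(f)=\bar f_0^*f_1^*\Theta$. The class $f_1^*\Theta$ restricts to zero on $E^G$, and is therefore zero.
\end{proof}

If $(X,\fs)$ is a closed real $\mathrm{spin}^c$ four-manifold with $H^1_-(X)=0$ and $k(X,\fs)=b^+_-(X)\geq2$, we write $m(X,\fs)$ for $m(\Psi(X,\fs))$.

\begin{define}
A \emph{nonvanishing splitting} along a real three-manifold $Y$ with $H^1_-(Y)=0$ is a closed real $\mathrm{spin}^c$ four-manifold $(X,\fs)$ with a decomposition $X=X_0\cup_YX_1$ into real four-manifolds, such that
\[H^1_-(X_i)=0,\qquad b^+_-(X_i)\geq1,\qquad k(X,\fs)=b^+_-(X),\qquad m(X,\fs)=1.\]
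\end{define}

The first two conditions imply $H^1_-(X)=0$ and $b^+_-(X)\geq 2$, so the last one makes sense.

\begin{prop}\label{prop:vanishing}
There is no nonvanishing splitting along a real $L$-space.
\end{prop}

\begin{proof}
Put $k_i=k(X_i,\fs)$ and $b_i=b^+_-(X_i)$. By Theorem~\ref{thm:gluing}, $\Psi(X,\fs)$ is the composite
\[S^{(k_0+k_1)\Rt}\xrightarrow{\Psi(X_0)\wedge1}S^{b_0}\wedge\SWFR(Y)\wedge S^{k_1\Rt}\xrightarrow{\epsilon\circ(1\wedge\Psi(X_1))}S^{b_0+b_1}.\]
The fixed parts are spheres of dimensions $0<b_0<b_0+b_1$. If $Y$ is a real $L$-space, then after suspension Lemma~\ref{lem:m}(2) applies and gives $m(X,\fs)=0$.
\end{proof}

\subsection{Real symplectic manifolds}

\begin{prop}\label{prop:taubes}
Let $X$ be a closed real symplectic manifold with $b_1(X)=0$ and $b^+_-(X)\geq2$. Its canonical $\mathrm{spin}^c$ structure $\fs$ has a real structure for which $k(X,\fs)=b^+_-(X)$ and $m(X,\fs)=1$.
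\end{prop}

\begin{proof}
Polar decomposition with respect to an invariant metric gives a compatible almost complex structure $J$ with $\tau_*J=-J\tau_*$. Then $I(\phi)=\overline{\tau^*\phi}$ is a real structure on the spinor bundle $\Lambda^{0,*}$.

The fixed set $X^\tau$ is Lagrangian or empty, so its normal Euler number is $-\chi(X^\tau)$. Let $t_\pm$ be the traces of $\tau^*$ on the self-dual and anti-self-dual harmonic forms. The Lefschetz and equivariant signature theorems give
\[2+t_++t_-=\chi(X^\tau),\qquad t_+-t_-=-\chi(X^\tau).\]
So $t_+=-1$, that is, $b^+_-=(b^++1)/2$. Since $c_1(\fs)^2=2\chi(X)+3\sigma(X)$, the number $k=k(X,\fs)$ is also $(b^++1)/2$.

Choose a finite-dimensional approximation of the Seiberg--Witten map which is equivariant for $S^1$ and $I$. It has the form
\[f\colon S^{\bC^{a+k}\oplus U}\longrightarrow S^{\bC^a\oplus U\oplus H^+}.\]
Here $S^1$ acts trivially on $U$ and on the space $H^+$ of self-dual harmonic forms, $I$ acts by conjugation on the complex summands and by $-\tau^*$ on $H^+$, and $f$ is the linear inclusion on $S^U$. The restriction of $f$ to the $I$-fixed spheres represents $\Psi(X,\fs)$.

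Choose a nonzero $I$-fixed vector $y\in H^+$. Let $M$ be the quotient by $S^1$ of the open subset of $(\bC^{a+k}-0)\times U$ on which $f\neq\infty$. Then $f-y$ is an $I$-equivariant section, with compact zero set, of a vector bundle $\mathcal E$ over $M$, and
\[\dim M=2a+2k-1+\dim U=2a+b^++\dim U=\operatorname{rank}\mathcal E.\]
Its number of zeros modulo two is the Seiberg--Witten invariant \cite[Proposition 3.3]{BF}, which is odd by Taubes's theorem \cite{Tau}. The fixed set $M^I$ is the corresponding open subset of $((\bR^{a+k}-0)\times U^I)/G$, and
\[\dim M^I=a+k+\dim U^I=a+b^+_-+\dim U^I=\operatorname{rank}\mathcal E^I.\]
The number of zeros modulo two of the restricted section is $m(X,\fs)$.

To compare the two counts, perturb the section equivariantly, with compact support, so that its restriction to $M^I$ is transverse to zero. At each of the finitely many zeros on $M^I$, the derivative is a direct sum of maps between the $(+1)$- and $(-1)$-eigenspaces of $I$. The first is invertible. By the two displayed equalities the second is a map between spaces of equal dimension, so a further equivariant perturbation makes it invertible. Finally, perturb equivariantly away from $M^I$, where the action is free, to achieve transversality everywhere. The zeros outside $M^I$ occur in pairs, and so $m(X,\fs)=1$.
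\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose $H^1_-(Y)=0$ and $Y$ has a taut real foliation. The manifold $X$ of Corollary~\ref{cor:embedding} is simply connected, so by Proposition~\ref{prop:taubes} it is a nonvanishing splitting along $Y$. By Proposition~\ref{prop:vanishing}, $Y$ is not a real $L$-space.
\end{proof}

\subsection{Equivariant surgery}

Let $(Y,\tau)$ be a real three-manifold containing an invariant solid torus $V=S^1\times D^2$ on which $\tau(z,x)=(-z,x)$. Regard $\mathbb T=\partial V$ as a Lie group. Let $a\in H_1(\mathbb T)$ be the meridian and $e$ the class of $S^1\times\{1\}$, so that $\tau$ acts on $\mathbb T$ as translation by $e/2$. For a primitive class $c$, let $V_c$ be the solid torus with boundary $\mathbb T$ and meridian $c$. The action of $\mathbb T$ on itself extends over $V_c$, and hence so does $\tau$. We obtain a real three-manifold
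\[Y(c)=(Y-\operatorname{int}V)\cup V_c.\]
Since $\tau$ belongs to a connected group acting on $\mathbb T$ and $V_c$, both have $H^*_-=0$. Therefore
\begin{equation}\label{eqn:cohomology}
H^*_-(Y(c))\cong H^*_-(Y-\operatorname{int}V)\cong H^*_-(Y).
\end{equation}

\begin{lem}\label{lem:toric}
Suppose that $c$ is congruent modulo two to $a$ or to $e$. Then there is a cobordism $W$ from $V$ to $V_c$, a product along the boundary, over which the action of $\mathbb T$ extends, such that $(W,\tau)$ is a real four-manifold with a spin structure to which $\tau$ lifts with order four.
\end{lem}

\begin{proof}
Consider the graph whose vertices are the slopes congruent to $a$ or $e$ modulo two, with an edge between slopes at distance one. The two automorphisms
\[(a,e)\mapsto(a+2e,e)\qquad\text{and}\qquad(a,e)\mapsto(a,e+2a)\]
act on this graph, and each fixes an endpoint of the edge $\{a,e\}$. So they preserve the component containing that edge. Together with $-1$ they generate the level two congruence subgroup of $\mathit{SL}_2(\bZ)$, which is transitive on the slopes in each class modulo two. The graph is therefore connected. Choose a path $a=c_0,c_1,\dots,c_n=c$ in it. Of any two consecutive vertices, one is congruent to $a$ and the other to $e$.

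The solid torus $V_{c_{i+1}}$ is obtained by integral surgery on the core of $V_{c_i}$. Let $W$ be the union of the traces of these surgeries. The action of $\mathbb T$ extends over each handle $D^2\times D^2$, with the circles in the classes $c_i$ and $c_{i+1}$ rotating the two factors. The element $\tau$ lies in one of these two circles, so it acts on the handle as $(1,-1)$ or $(-1,1)$. Its fixed set in $W$ is thus a surface or empty.

Give $\mathbb T$ the spin structure which restricts to the bounding one on both $a$ and $e$. Whether a slope is bounding depends only on its class modulo two, so all the $c_i$ are bounding. Hence the spin structure extends over each $V_{c_i}$ and over each handle. The involution is the time-$\frac12$ map of the circle action in the direction $e$. Lift this flow to the spin bundle. Its time-one map is $-1$, because $e$ is bounding, and so the lift of $\tau$ has order four.
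\end{proof}

\begin{prop}\label{prop:persist}
Suppose that $H^1_-(Y)=0$ and that $c$ is congruent modulo two to $a$ or to $e$. If there is a nonvanishing splitting along $Y$, then there is one along $Y(c)$.
\end{prop}

\begin{proof}
Let $(X,\fs)$ be the given splitting, and write it as $X_0\cup([-1,1]\times Y)\cup X_1$. After rounding corners, $B=[-1,1]\times V$ is the real manifold $S^1\times B^3$ of Example~\ref{ex:circle}. Let $B'=W\cup_{V_c}(-W)$ be the double of the cobordism of Lemma~\ref{lem:toric}. It has the same boundary as $B$, and we put
\[X^\circ=X-\operatorname{int}B,\qquad X'=X^\circ\cup B'.\]
The middle level of $X'$ is $Y(c)$. It divides $X'$ into pieces $X_i'$, each obtained from a collared copy of $X_i$ by attaching $\pm W$ along a solid torus. The group $\mathbb T$ acts on $W$ and $B'$, so both have $H^*_-=0$. The Mayer--Vietoris sequence now gives $H^1_-(X_i')=0$ and $H^1_-(X^\circ)=0$, and
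\[b^+_-(X')=b^+_-(X^\circ)=b^+_-(X).\]
Since $X_i\subset X_i'$, we also have $b^+_-(X'_i)\geq1$.

The spin structure on $W$ doubles to one on $B'$, which defines a real $\mathrm{spin}^c$ structure. Its restriction to $\partial B'=\partial B$ extends over $B$, as the product of $[-1,1]$ with the structure on $V$. By the uniqueness in Example~\ref{ex:circle}, this extension is isomorphic to $\fs|_B$. So $\fs|_{X^\circ}$ extends over $B'$ to a real $\mathrm{spin}^c$ structure $\fs'$ on $X'$. The manifold $B'$ is spin and, being a double, has signature zero. Hence $k(B')=k(B)=0$, and $k(X',\fs')=k(X,\fs)=b^+_-(X')$.

It remains to compute $m(X',\fs')$. By Theorem~\ref{thm:gluing} and Example~\ref{ex:circle}, both $\Psi(B)$ and $\Psi(B')$ are stable $G$-maps
\[S^0\longrightarrow\SWFR(S^1\times S^2)\simeq S^0,\]
and they are equivalences on fixed sets because $b^+_-(B)=b^+_-(B')=0$. Apply the gluing formula along $S^1\times S^2$. It shows that $\Psi(X,\fs)$ and $\Psi(X',\fs')$ are obtained from the single map $\epsilon\circ(1\wedge\Psi(X^\circ))$ by precomposing with suspensions of $\Psi(B)$ and $\Psi(B')$, respectively. Lemma~\ref{lem:m}(1) gives $m(X',\fs')=m(X,\fs)=1$.
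\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
Let $(Y,\tau)$ be the double cover of $N$ defined by $w$. The lift of $\cF$ is a taut real foliation. Let $\mu$ and $\ell$ be a meridian and a longitude of $J_i$. Since $w(J_i)=1$, the preimage of a neighborhood of $J_i$ is an invariant solid torus as above, with $a$ lying over $\mu$ and $e$ over $2\ell$. Write the surgery slope as $x\mu+\Delta_i\ell$. The corresponding slope upstairs is
\[c=\begin{cases}xa+\tfrac12\Delta_ie&\text{if $\Delta_i$ is even,}\\ 2xa+\Delta_ie&\text{if $\Delta_i$ is odd.}\end{cases}\]
If four divides $\Delta_i$, then $x$ is odd and $c\equiv a$ modulo two. If $\Delta_i$ is odd, then $c\equiv e$. Thus $\Sigma_w(N')$ is obtained from $Y$ by finitely many surgeries of the kind allowed in Proposition~\ref{prop:persist}.

Suppose that $\Sigma_w(N')$ is a real $L$-space. Then $H^1_-(Y)=0$ by \eqref{eqn:cohomology}. By Corollary~\ref{cor:embedding} and Proposition~\ref{prop:taubes} there is a nonvanishing splitting along $Y$. Applying Proposition~\ref{prop:persist} once for each component of $J$, we obtain one along $\Sigma_w(N')$, contrary to Proposition~\ref{prop:vanishing}. The last assertion of the theorem follows from Proposition~\ref{prop:localization}.
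\end{proof}

\section{Examples in Dehn surgery}\label{sec:examples}

\subsection{Surgeries on knots}

Let $N=S^3_{p/q}(K)$ have a taut foliation with $w=w(\cF)\neq0$. Then $p$ is even and $q$ is odd, and $w$ restricts on the knot exterior to the linking number with $K$ modulo two. Let $K^*\subset N$ be the core of the surgery torus. The meridian of $K$ is homologous to $\pm qK^*$, so $w(K^*)=1$.

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Suppose that $N$ and $w$ are as above. The surgery on $K^*$ which returns $S^3$ has odd distance $|q|$, and $\Sigma_w(S^3)=\Sigma(K)$. By Theorem~\ref{thm:surgery}, $\Sigma(K)$ is not a real $L$-space. This proves the first assertion. If $K$ is alternating or quasi-alternating, then $\Sigma(K)$ is an $L$-space \cite{OS05a}, and hence a real $L$-space by Proposition~\ref{prop:localization}. The weak foliations of an Anosov flow have no closed leaves, so they are taut.

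Now let $K'$ be obtained from $K$ by the twisting moves. Each move is undone by a surgery with slope $1/4j$, for some integer $j$, on a circle that links the knot an odd number of times. Such a slope is congruent to the meridian modulo two, so the surgery does not change the parity of linking numbers with the knot. Isotope each circle off the solid tori of the preceding surgeries. We find that $(S^3,K)$ is obtained from $(S^3,K')$ by surgery on a link $J'$ whose components all link $K'$ an odd number of times, with all distances divisible by four. If a surgery on $K'$ had a taut foliation with $w\neq0$, then Theorem~\ref{thm:surgery}, applied to $J=J'\cup(K')^*$, would again show that $\Sigma(K)$ is not a real $L$-space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lens}]
Suppose that $N=S^3_{p/q}(K)$ has a taut foliation with $w\neq0$. Since $TN$ is trivial, the tangent plane field has total Stiefel--Whitney class $(1+w)^{-1}$, and so $w^3=0$. The degree-one map $N\to L(p,q)$ is an isomorphism on cohomology. On $L(p,q)$ with $p$ even, the nonzero class in $H^1(L(p,q);\bF)$ has vanishing cube exactly when four divides $p$. Hence four divides $p$, and so it divides the distance $|p-nq|$ between the slopes $p/q$ and $n$. By Theorem~\ref{thm:surgery}, the double cover of $S^3_n(K)$ is not an $L$-space. This is a contradiction, since it is a lens space.

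For $r\geq2g(K)-1$ the manifold $S^3_r(K)$ is an $L$-space \cite{OS11}, so it has no coorientable taut foliation either \cite{OS04,Bow,KR}.
\end{proof}

\subsection{The hypotheses are needed}

Both examples use the twisted interval bundle over the Klein bottle,
\[Q=\big(\bR^2/\bZ^2\times[-1,1]\big)\big/\big((x,y,t)\sim(x+\tfrac12,-y,-t)\big).\]
The circles in the $x$-direction make $Q$ a Seifert space over the disk with two singular fibers of order two.

\begin{example}\label{ex:sharp}
Let $\mathcal O$ be a hyperbolic orbifold with underlying space $\bR P^2$ and cone points of orders two and three, and let $N$ be its unit tangent bundle. This is an $L$-space \cite{BGW}. The weak stable foliation of the geodesic flow is smooth and transverse to the fibers, so it is taut, and its class $w$ is pulled back from the orientation character of $\mathcal O$.

Cutting $\mathcal O$ along a one-sided simple closed geodesic gives $N=E\cup Q$, where $E$ is the unit tangent bundle of a disk with cone points of orders two and three. Thus $E$ is the exterior of a trefoil, whose meridian is the tangent lift of the boundary of the disk. This curve is the regular fiber of $Q$. The singular fibers of $Q$ are the two lifts of the geodesic; let $J$ be one of them, so that $w(J)=1$. Surgery on $J$ along the slope of the regular fiber has distance two. It turns $Q$ into the connected sum of $\bR P^3$ with a solid torus whose meridian is the regular fiber. So $N'=\bR P^3$ and $\Sigma_w(N')=S^3$. The conclusion of Theorem~\ref{thm:surgery} therefore fails for distance two.
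\end{example}

\begin{example}
Let $K$ be the $(2,1)$-cable of the right-handed trefoil, and let $E$ be the exterior of the trefoil. Then $S^3_0(K)=E\cup Q$, with the regular fiber of $Q$ glued to the slope $1/2$ on $\partial E$. The filling of $E$ along this slope is the Brieskorn sphere $-\Sigma(2,3,11)$, in which the core is a singular fiber. This manifold is a quotient of $\widetilde{\mathit{SL}}_2(\bR)$, so it has a smooth foliation transverse to its Seifert fibers. The restriction to $E$ meets the boundary in circles of slope $1/2$. Extend it over $Q$ by the surfaces $y=\text{constant}$, which are annuli together with two M\"obius bands. Every leaf meets a Seifert fiber of $E$, so the result is taut, and it is not coorientable because of the M\"obius bands. Thus Theorem~\ref{thm:knots} does not hold for all knots.
\end{example}

\begin{thebibliography}{KMOS07}

\bibitem[Bar25]{Bar} D. Baraglia, \emph{Exotic embedded surfaces and involutions from Real Seiberg--Witten theory}, arXiv:2504.00281.

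\bibitem[BF04]{BF} S. Bauer and M. Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten invariants: I}, Invent. Math. \textbf{155} (2004), 1--19.

\bibitem[BGW13]{BGW} S. Boyer, C. McA. Gordon, and L. Watson, \emph{On $L$-spaces and left-orderable fundamental groups}, Math. Ann. \textbf{356} (2013), 1213--1245.

\bibitem[BGX26]{BGX} F. Binns, G. Guth, and Y. Xiao, \emph{Real sutured Heegaard Floer homology}, arXiv:2607.11082.

\bibitem[BH24]{BH} D. Baraglia and P. Hekmati, \emph{New invariants of involutions from Seiberg--Witten Floer theory}, arXiv:2403.00203.

\bibitem[Bow16]{Bow} J. Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. \textbf{26} (2016), 1255--1296.

\bibitem[DK07]{DK} B. Deroin and V. Kleptsyn, \emph{Random conformal dynamical systems}, Geom. Funct. Anal. \textbf{17} (2007), 1043--1105.

\bibitem[EH02]{EH} J. Etnyre and K. Honda, \emph{Tight contact structures with no symplectic fillings}, Invent. Math. \textbf{148} (2002), 609--626.

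\bibitem[Eli04]{Eli} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. \textbf{8} (2004), 277--293.

\bibitem[EMM22]{EMM} J. Etnyre, H. Min, and A. Mukherjee, \emph{On 3-manifolds that are boundaries of exotic 4-manifolds}, Trans. Amer. Math. Soc. \textbf{375} (2022), 4307--4332.

\bibitem[ET98]{ET} Y. Eliashberg and W. Thurston, \emph{Confoliations}, University Lecture Series, vol.~13, American Mathematical Society, 1998.

\bibitem[GM25]{GM} G. Guth and C. Manolescu, \emph{Real Heegaard Floer homology}, arXiv:2504.09034.

\bibitem[Has94]{Has} B. Hasselblatt, \emph{Regularity of the Anosov splitting and of horospheric foliations}, Ergodic Theory Dynam. Systems \textbf{14} (1994), 645--666.

\bibitem[Hen25]{Hen} K. Hendricks, \emph{A note on real Heegaard Floer homology and localization}, arXiv preprint, 2025.

\bibitem[Jo26]{Jo} W. Jo, \emph{Fr\o yshov invariants in Real Seiberg--Witten Floer theory}, arXiv:2612.09893.

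\bibitem[KLT20]{KLT} \c{C}. Kutluhan, Y.-J. Lee, and C. H. Taubes, \emph{$\mathrm{HF}=\mathrm{HM}$, I--V}, Geom. Topol. \textbf{24} (2020).

\bibitem[KM04]{KM04} P. Kronheimer and T. Mrowka, \emph{Witten's conjecture and Property P}, Geom. Topol. \textbf{8} (2004), 295--310.

\bibitem[KMOS07]{KMOS} P. Kronheimer, T. Mrowka, P. Ozsv\'ath, and Z. Szab\'o, \emph{Monopoles and lens space surgeries}, Ann. of Math. (2) \textbf{165} (2007), 457--546.

\bibitem[KMT24]{KMT} H. Konno, J. Miyazawa, and M. Taniguchi, \emph{Involutions, links, and Floer cohomologies}, J. Topol. \textbf{17} (2024).

\bibitem[KR17]{KR} W. Kazez and R. Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. \textbf{21} (2017), 3601--3657.

\bibitem[Li22]{Li22} J. Li, \emph{Monopole Floer homology and real structures}, arXiv:2211.10442.

\bibitem[Li26]{Li26} J. Li, \emph{Real monopole Floer homology and the Alexander polynomial}, arXiv:2611.14806.

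\bibitem[LM18a]{LM18a} T. Lidman and C. Manolescu, \emph{The equivalence of two Seiberg--Witten Floer homologies}, Ast\'erisque \textbf{399} (2018).

\bibitem[LM18b]{LM18b} T. Lidman and C. Manolescu, \emph{Floer homology and covering spaces}, Geom. Topol. \textbf{22} (2018), 2817--2838.

\bibitem[LO26]{LO} R. Lipshitz and P. Ozsv\'ath, \emph{Real bordered Floer homology}, arXiv:2604.20565.

\bibitem[Miy23]{Miy} J. Miyazawa, \emph{A gauge theoretic invariant of embedded surfaces in 4-manifolds and exotic $P^2$-knots}, arXiv:2312.02041.

\bibitem[MPT25]{MPT} J. Miyazawa, J. Park, and M. Taniguchi, \emph{A satellite formula for real Seiberg--Witten Floer homotopy types}, arXiv:2504.03270.

\bibitem[Nak20]{Nak} N. Nakamura, \emph{Real structures and the $\mathrm{Pin}^-(2)$-monopole equations}, Internat. J. Math. \textbf{31} (2020).

\bibitem[OS04]{OS04} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. \textbf{8} (2004), 311--334.

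\bibitem[OS05a]{OS05a} P. Ozsv\'ath and Z. Szab\'o, \emph{On the Heegaard Floer homology of branched double-covers}, Adv. Math. \textbf{194} (2005), 1--33.

\bibitem[OS05b]{OS05b} P. Ozsv\'ath and Z. Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology \textbf{44} (2005), 1281--1300.

\bibitem[OS11]{OS11} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and rational surgeries}, Algebr. Geom. Topol. \textbf{11} (2011), 1--68.

\bibitem[\"OS15]{OzSa} F. \"Ozt\"urk and N. Salepci, \emph{Real open books and real contact structures}, Adv. Geom. \textbf{15} (2015), 415--431.

\bibitem[Sri26]{Sri} E. Srivastava, \emph{Absolute $\bZ/2$ gradings in real Heegaard Floer homology}, arXiv:2602.21385.

\bibitem[Tau94]{Tau} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem[TW09]{TW} G. Tian and S. Wang, \emph{Orientability and real Seiberg--Witten invariants}, Internat. J. Math. \textbf{20} (2009), 573--604.

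\bibitem[Vaf15]{Vaf} F. Vafaee, \emph{On the knot Floer homology of twisted torus knots}, Int. Math. Res. Not. IMRN (2015), no.~15, 6516--6537.

\bibitem[Wei91]{Wei} A. Weinstein, \emph{Contact surgery and symplectic handlebodies}, Hokkaido Math. J. \textbf{20} (1991), 241--251.

\end{thebibliography}

\end{document}
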